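\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{construct}[thm]{Construction}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\MCM}{MCM}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\coh}{coh}
\newcommand{\sMCM}{\underline{\MCM}}
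\newcommand{\sHom}{\underline{\Hom}}
\newcommand{\sEnd}{\underline{\End}}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}

\begin{document}

\title[Cluster tilting and hypersurfaces of corank five]{Cluster tilting modules over Gorenstein rings and hypersurfaces of corank five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{13C14, 13D07, 14A22, 16G50}
\keywords{Cluster tilting, matrix factorizations, Kn\"orrer periodicity, non-commutative resolutions}

\begin{abstract}
Let $R$ be a complete Gorenstein isolated singularity over an algebraically closed field of characteristic not $2$. In dimension three, the cluster tilting $R$-modules are the generators that give non-commutative crepant resolutions. We prove that in higher dimension a cluster tilting module can exist only if $R$ is an odd-dimensional hypersurface whose equation, apart from a sum of squares, involves at most five variables. We also prove that five is optimal, by constructing infinitely many five-dimensional hypersurfaces which have cluster tilting modules and do not come from threefolds by Kn\"orrer periodicity. The same sharp bound holds for odd-dimensional isolated hypersurface singularities having a faithful module whose endomorphism ring has finite global dimension.
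\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a complete Cohen-Macaulay local ring of dimension $d$, and write $\MCM(R)$ for its category of maximal Cohen-Macaulay modules. The following notion is due to Iyama \cite{I1}.

\begin{dfn}\label{defCT}
A module $M\in\MCM(R)$ is \textit{$n$-cluster tilting} if
\begin{align*}
\add(M)&=\{X\in\MCM(R)\mid \Ext^i_R(M,X)=0 \text{ for } 0<i<n\}\\
&=\{X\in\MCM(R)\mid \Ext^i_R(X,M)=0 \text{ for } 0<i<n\}.
\end{align*}
When $n=2$ we say that $M$ is \textit{cluster tilting}.
\end{dfn}

Over Gorenstein isolated singularities, two sources of such modules with $n\geq2$ are known. The first is geometric. When $n=d-1$, they are the generators whose endomorphism rings are non-commutative crepant resolutions (NCCRs) in the sense of Van den Bergh, see \cite{I2,V}. The second is Kn\"orrer periodicity, which carries a cluster tilting module over a hypersurface $f=0$ to one over $f+p^2+q^2=0$, and back. Burban, Iyama, Keller and Reiten combined the two to prove the next result in characteristic $0$. Dao and Huneke then gave a homological proof which also covers odd characteristic.

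\begin{thm}[\cite{BIKR,DH}]\label{BIKR}
Let $k$ be an algebraically closed field of characteristic not $2$. A reduced ring $k[[x,y]]/(f)$ has a cluster tilting module exactly when all branches of $f$ are smooth.
\end{thm}

To our knowledge, every earlier cluster tilting module over a Gorenstein ring of dimension greater than three is obtained by periodicity from an NCCR of a threefold. Whether this must be so is a question about coranks. In suitable coordinates, the equation of a singular hypersurface is
$$g(x_1,\dots,x_m)+x_{m+1}^2+\dots+x_{d+1}^2,\qquad g\in(x_1,\dots,x_m)^3,$$
and $m$ is called its \textit{corank}. An odd-dimensional hypersurface is related to a threefold by periodicity if and only if $m\leq 4$. Theorem \ref{BIKR} treats $m\leq2$. The cones over del Pezzo surfaces of degrees two and three give examples with $m=3$ and $m=4$, see \cite{V}.

We find the exact range. From now on $k$ is an algebraically closed field of characteristic not $2$. An \textit{isolated singularity} is a non-regular complete Noetherian local $k$-algebra with residue field $k$ whose punctured spectrum is regular. Our first result (Corollary \ref{mainGor}) says that nothing new happens beyond dimension five.

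\begin{thmA}
Let $R$ be a Gorenstein isolated singularity of dimension $d\geq3$. Suppose that $R$ has an $n$-cluster tilting module, where $n\geq 2$ and $n\neq d-1$. Then $n=2$, $d$ is odd, and $R$ is a hypersurface of corank at most $5$.
\end{thmA}

One might expect the bound to be $4$. Our second result (Theorem \ref{mainExist} and Lemma \ref{isolated}) shows that there is a third source of cluster tilting modules.

\begin{thmB}
Let $\phi_1,\phi_2,\phi_3\in(x,y)k[[x,y]]$, and suppose that the corank $5$ hypersurface
$$R=k[[x,y,z,u,v,w]]\Big/\Big(z^2+xu^2+yv^2+xyw+\prod_{i=1}^3(w+\phi_i^2)\Big)$$
is an isolated singularity. Then $R$ has a cluster tilting module. Infinitely many non-isomorphic rings arise in this way.
\end{thmB}

For instance, over $\mathbb C$ the theorem applies to
$$z^2+xu^2+yv^2+xyw+w^3+(x+y)^6.$$
By Kalck's classification \cite{Ka}, the dg singularity category of this ring is not that of any complete local $\mathbb C$-algebra of dimension three.

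The bound in Theorem A uses no vanishing of $\Ext$. It comes from the following statement (Theorem \ref{mainBound}), which is also sharp by Theorem B.

\begin{thmC}
Let $R$ be an isolated hypersurface singularity of odd dimension. If $\End_R(M)$ has finite global dimension for some finitely generated faithful module $M$, then $R$ has corank at most $5$.
\end{thmC}

We do not obtain a criterion like Theorem \ref{BIKR} for all hypersurfaces of corank $3$, $4$ or $5$. That would include deciding which hypersurface threefolds have an NCCR. We also do not treat rings that are not Gorenstein.

Several ideas are borrowed. The reduction of Theorem A to hypersurfaces is the periodicity argument of Herzog \cite{He} and of Erdmann and Holm \cite{EH}. Dao, Iyama, Takahashi and Vial \cite{DITV} asked which rings have a module as in Theorem C. They showed that such a module constrains the Grothendieck group, and for graded rings they deduced rationality of the singularity through Chow groups. We detect classes in the Grothendieck group by a $2$-form, as Mumford did for zero-cycles \cite{Mum}. The form is a local version of Mukai's \cite{Muk}. The new ingredient is an explicit two-parameter family of matrix factorizations on which the form is nonzero, available as soon as the corank is at least six.

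For Theorem B we relate $R$ to a threefold with an action of the Klein four-group, by the McKay correspondence for singularity categories \cite{KV,QV}. We then construct an NCCR of the threefold that is stable under the group. Here we adapt Van den Bergh's method of lifting bundles from a del Pezzo surface \cite{V}, and we use universal extensions as in \cite{HP}. Tilting bundles on weak del Pezzo surfaces, without a group action, are studied in \cite{To}.

Section \ref{notation} collects the tools. Theorems A and C are proved in Section \ref{bound}, and Theorem B in Section \ref{dim5}. These two sections are independent of each other.

\section{Notations and preliminary results}\label{notation}

Modules are finitely generated. Let $(R,\m)$ be a Gorenstein isolated singularity of dimension $d\geq2$, with punctured spectrum $U$. The stable category $\sMCM(R)$ is triangulated, and is equivalent to the singularity category $D_{sg}(R)$ \cite{Bu}. By Auslander-Reiten duality \cite{Au}, the spaces $\sHom(X,Y)$ and $\sHom(Y,X[d-1])$ are dual over $k$.

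Cluster tilting objects of a triangulated category are defined as in Definition \ref{defCT}. An object $T$ of $\sMCM(R)$ is cluster tilting if and only if the module $R\oplus T$ is.

\subsection{Matrix factorizations and Kn\"orrer periodicity}
Let $S$ be a power series ring over $k$ and $0\neq f\in S$ a non-unit. We view a matrix factorization of $f$ as a $\mathbb Z/2$-graded free $S$-module with an odd endomorphism $D$ such that $D^2=f$. Reducing modulo $f$ gives a periodic free resolution of a maximal Cohen-Macaulay module. This identifies the homotopy category of factorizations with $\sMCM(S/(f))$ \cite{Ei}. The shift exchanges the two components of $D$.

\begin{thm}[Kn\"orrer \cite{Kn}]\label{Kno}
Tensoring with the factorization $(p+\sqrt{-1}\,q,\ p-\sqrt{-1}\,q)$ gives a triangle equivalence
$$\mathsf K:\sMCM(S/(f))\longrightarrow\sMCM(S[[p,q]]/(f+p^2+q^2)).$$
\end{thm}

\subsection{Traces}
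A module $X\in\MCM(R)$ is locally free on $U$. Restriction to $U$ and the usual trace give a map
$$\tr:\Ext^{d-1}_R(X,X)\to H^{d-1}(U,\mathcal End\,X)\to H^{d-1}(U,\OO_U).$$

\begin{lem}\label{socle}
Let $0\neq\alpha\in\Ext^{d-1}_R(X,X)$ satisfy $\End_R(X)\alpha=k\alpha$. Then $\tr(\alpha)\neq0$.
\end{lem}

\begin{proof}
The complex $R\Gamma_\m\RHom_R(X,X)=\RHom_R(X,H^d_\m(X))[-d]$ has no cohomology in degrees below $d$. So $\alpha$ has nonzero image in $H^{d-1}(U,\mathcal End\,X)=H^d_\m(\End_RX)$. By local duality, some $R$-linear map $\End_R(X)\to R$ sends this image to a nonzero element of $H^d_\m(R)$.

The trace pairing is perfect on $U$ and $\End_R(X)$ is reflexive. Hence this map is $\tr(\beta\,\cdot)$ for some $\beta\in\End_R(X)$. Thus $\tr(\beta\alpha)\neq0$, and $\beta\alpha$ is a scalar multiple of $\alpha$.
\end{proof}

\subsection{Tilting bundles and singularity categories}\label{tilt}
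Let $Y$ be projective over a complete Noetherian local ring. A vector bundle $\TT$ on $Y$ is \textit{tilting} if $\Ext^{>0}_Y(\TT,\TT)=0$ and $\RHom_Y(\TT,N)\neq0$ for every nonzero $N\in D^-(\coh Y)$. In that case $D^b(\coh Y)\simeq D^b(\End_Y\TT)$ \cite[Lemma 3.3]{TU}.

On both sides, an object $P$ is perfect if and only if, for each $N$, only finitely many groups $\Hom(P,N[i])$ are nonzero. So the singularity categories are equivalent as well. In particular, if $Y$ is regular then $\End_Y(\TT)$ has finite global dimension.

We need two more results.

\begin{thm}[{Orlov \cite[Theorem 2.10]{Or}}]\label{Orlov}
Let $Y$ be projective over a complete Noetherian local $k$-algebra, and suppose that its singular locus is one closed point $o$. Then $D_{sg}(Y)$ and $D_{sg}(\widehat\OO_{Y,o})$ have equivalent idempotent completions.
\end{thm}

\begin{thm}[{\cite[5.2.1]{I2}, \cite[4.2]{V}; see also \cite[Section 3]{DH}}]\label{Iyama}
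Let $B$ be a Gorenstein isolated singularity of dimension $3$, and let $M\in\MCM(B)$ have a free summand. If $\End_B(M)$ is maximal Cohen-Macaulay and has finite global dimension, then $M$ is cluster tilting.
\end{thm}

\section{Global dimension of endomorphism rings and the corank}\label{bound}

We first reduce Theorem A to hypersurfaces.

\begin{prop}\label{reduce}
Let $R$ be a Gorenstein isolated singularity of dimension $d\geq3$. Let $M$ be an $n$-cluster tilting module, with $n\geq2$ and $n\neq d-1$. Then $R$ is a hypersurface, $n=2$, $d$ is odd, and $\End_R(M)$ has finite global dimension.
\end{prop}

\begin{proof}
We have $R\in\add(M)$. Also $M$ is not free, since $R$ is not regular. Given $X_0\in\MCM(R)$, take successive right $\add(M)$-approximations
$$0\to X_{j+1}\to M_j\to X_j\to0.$$
By induction, $\Ext^i_R(M,X_j)=0$ for $1\leq i\leq j\leq n-1$. Hence $X_{n-1}\in\add(M)$.

For an arbitrary module $X_0$, the same process reaches $\MCM(R)$ after $d$ steps. So $\Hom_R(M,X_0)$ has finite projective dimension over $\End_R(M)$. Every second syzygy over $\End_R(M)$ has this form, so the global dimension is finite.

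Put $e=d-1-n\neq0$. For $0<i<n$ the space $\sHom(M,M[e+i])$ is dual to $\sHom(M,M[n-i])=0$. Thus $[e]$ permutes the non-free indecomposable summands of $M$, and these have periodic resolutions. By the first paragraph, every module in $\MCM(R)$ has bounded Betti numbers. The same is then true of $k$, and so $R$ is a hypersurface \cite[Section 8.1]{Av}.

Now $[2]$ is the identity, so $\Ext^2_R(M,M)=\sEnd(M)\neq0$ and $n=2$. If $d$ were even, $\Ext^1_R(M,M)$ would be dual to $\sEnd(M)$, which is impossible.
\end{proof}

From here through Proposition \ref{family}, $R=S/(f)$ is an isolated hypersurface singularity of odd dimension $d\geq3$. Put
$$R'=R[[s,t]],\qquad U'=\Spec R'\setminus V(\m R').$$
The scheme $U'$ is regular by the Jacobian criterion, so modules in $\MCM(R')$ are locally free on it. An $R'$-module is \textit{extended} if it is $X\otimes_RR'$ for an $R$-module $X$. We write $G(R')$ for the Grothendieck group of $R'$-modules. It is also the Grothendieck group of the exact category $\MCM(R')$.

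\begin{construct}\label{form}
Let $N\in\MCM(R')$, and choose a free resolution $(F,\delta)$ with bases. Differentiating the entries of $\delta$ with respect to $s$ and $t$ gives maps $\delta_s$ and $\delta_t$. They anticommute with $\delta$, so they define classes in $\Ext^1_{R'}(N,N)$. These classes do not depend on the choices. Indeed, if $\psi:F\to F'$ is a comparison map, differentiating $\delta'\psi=\psi\delta$ shows that $\delta'_s\psi-\psi\delta_s$ is null-homotopic.

Lift $\delta$ to matrices $\tilde\delta$ over $S[[s,t]]$, and let $\chi$ be the reduction of $\tilde\delta^2/f$ modulo $f$. This is the Eisenbud operator, and its class in $\Ext^2_{R'}(N,N)$ is also independent of the choices \cite{Ei}. Restricting to $U'$ and taking the trace, we define
$$\tau(N)=\tr\big(\chi^{(d-3)/2}\,\delta_s\,\delta_t\big)\in H^{d-1}(U',\OO_{U'}).$$
\end{construct}

\begin{lem}\label{additive}
The function $\tau$ defines a homomorphism on $G(R')$ which vanishes on the image of $G(R)$.
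\end{lem}

\begin{proof}
Let $0\to N_1\to N\to N_2\to0$ be exact in $\MCM(R')$. Choose an exact sequence of free resolutions $0\to F_1\to F\to F_2\to0$, with compatible bases, and a block triangular lift $\tilde\delta$. Then $\chi,\delta_s,\delta_t$ preserve $F_1$ and induce the corresponding maps on $F_1$ and $F_2$.

Let $H\subset\Hom(F,N)$ be the subcomplex of maps that send $F_1$ into $N_1$. There is an exact sequence
$$0\to\Hom(F_2,N)\to H\to\Hom(F_1,N_1)\to0.$$
So on $U'$ the complex $H$ resolves the sheaf $\mathcal E$ of endomorphisms of $N$ preserving $N_1$. The cocycle $\chi^{(d-3)/2}\delta_s\delta_t$ therefore gives a class in $H^{d-1}(U',\mathcal E)$, which induces the classes used to define $\tau(N)$, $\tau(N_1)$ and $\tau(N_2)$. On $\mathcal E$ we have $\tr_N=\tr_{N_1}+\tr_{N_2}$. Hence $\tau$ is additive.

The image of $G(R)$ is generated by extended maximal Cohen-Macaulay modules, and for these we can take $\delta_s=0$.
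\end{proof}

The next argument is close to those of \cite[Section 2]{DITV}, but does not require $M$ to be a generator on $U$.

\begin{prop}\label{vanish}
Suppose that $A=\End_R(M)$ has finite global dimension for a faithful module $M$. Then $G(R)\to G(R')$ is surjective. In particular $\tau=0$.
\end{prop}

\begin{proof}
Put $M'=M\otimes_RR'$ and $A'=\End_{R'}(M')=A[[s,t]]$. The ring $A'$ has finite global dimension. Its projective modules are extended from $A$, since $A$ and $A'$ are semiperfect with the same semisimple quotient. Thus, for $N\in\MCM(R')$, the object
$$C(N)=\Hom_{R'}(M',N)\otimes^L_{A'}M'$$
is represented by a bounded complex of extended modules.

On $U'$ the module $N$ is locally free, so $\Hom_{R'}(M',N)\cong N\otimes_{R'}\Hom_{R'}(M',R')$ there. Hence
$$[C(N)]=[N]\cdot\gamma\quad\text{in }K_0(U'),$$
where $\gamma\in K_0(U)$ is the class of $\Hom_R(M,R)\otimes^L_AM$. The ring $R$ is a domain, and over its fraction field $A$ is the full matrix algebra of the nonzero vector space given by $M$. So $\gamma$ has rank one. Classes of rank zero in $K_0(U)$ are nilpotent, because $U$ is quasi-affine and Noetherian of finite dimension. Therefore $\gamma$ is a unit of $K_0(U)$.

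It follows that $[N]$ lies in the image of $K_0(U)\to K_0(U')$. The map $G(R)\to K_0(U)$ is onto. The kernel of $G(R')\to K_0(U')$ is the image of $G(k[[s,t]])=\mathbb Z$, and is generated by the extended module $R'/\m R'$. This proves surjectivity.
\end{proof}

We now construct a module with $\tau\neq0$. The Clifford algebra description of the residue field used below is standard, see \cite{BEH,Dy}.

\begin{prop}\label{family}
If $R$ has corank $m\geq6$, then $\tau\neq0$.
\end{prop}

\begin{proof}
Let $r$ be the even number among $m$ and $m+1$. We may assume that $f$ is $f_0$ plus a sum of an even number of squares of further variables, where
$$f_0=g\ \text{ if } r=m,\qquad f_0=g+x_r^2\ \text{ if } r=m+1.$$
Here $g$ lies in the ideal $\mathfrak a=(x_1,\dots,x_m)^3$ of $k[[x_1,\dots,x_m]]$. Put $S_0=k[[x_1,\dots,x_r]]$, with maximal ideal $\n$. Divide the indices into the blocks
$$I_1=\{1,2,3\},\qquad I_2=\{4,\dots,r\}.$$
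Both blocks have odd size. Since $m\geq6$, each contains at least three indices $\leq m$.

\smallskip
\textit{Step 1: a quadratic form.}
A monomial of degree at least three has two factors whose indices lie in the same block. Choose such a pair for each monomial. This gives a continuous $k$-linear map $h\mapsto Q(h)$ from $\mathfrak a$ to symmetric block diagonal $m\times m$ matrices with entries in $(x_1,\dots,x_m)$, such that $\sum Q(h)_{ij}x_ix_j=h$. Extend it coefficientwise to $\mathfrak a[[s,t]]$.

Let $q(h)=Q(h)$ if $r=m$. If $r=m+1$, let $q(h)$ be $Q(h)$ with one more diagonal entry, equal to $1$. Denote the two blocks of $q(h)$ by $q_1(h)$ and $q_2(h)$. Each has at least three rows with entries in $(x_1,\dots,x_m)$, so $\det q_\nu(h)\in\mathfrak a[[s,t]]$. Put $\epsilon_\nu=(-1)^{|I_\nu|(|I_\nu|-1)/2}$. The equation
\begin{equation}\label{fixed}
h=g+\epsilon_1s^2\det q_1(h)+\epsilon_2t^2\det q_2(h)
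\end{equation}
has a solution $h\in\mathfrak a[[s,t]]$, since its right side is an $(s,t)$-adic contraction. Fix this solution and write $q=q(h)$. Then $q\equiv q(g)$ modulo $(s,t)^2$.

\smallskip
\textit{Step 2: a matrix factorization.}
Let $C$ be the Clifford algebra over $S_0[[s,t]]$ with odd generators $e_1,\dots,e_r$ and relations $e_ie_j+e_je_i=2q_{ij}$. We use the basis of ordered monomials in the $e_i$. Let $\omega_\nu\in C$ be the image of $\bigwedge_{i\in I_\nu}e_i$ under the Chevalley isomorphism from the exterior algebra to $C$. These elements are odd, and
$$\omega_\nu^2=\epsilon_\nu\det q_\nu,\qquad \omega_1\omega_2=-\omega_2\omega_1.$$
These are polynomial identities in the entries of $q_1,q_2$, compatible with changes of basis in each block. So it suffices to check them for diagonal matrices, where $\omega_\nu$ is the ordered product of the $e_i$ with $i\in I_\nu$.

Let $\lambda$ be left multiplication by $\sum x_ie_i$. For odd $c\in C$ and homogeneous $\xi\in C$, put $\rho(c)\xi=(-1)^{|\xi|}\xi c$. Then $\rho(c)$ anticommutes with $\lambda$, and $\rho(c)^2\xi=-\xi c^2$. Define
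$$D=\lambda+\rho(s\omega_1+t\omega_2).$$
By \eqref{fixed},
$$D^2=\sum q_{ij}x_ix_j-\epsilon_1s^2\det q_1-\epsilon_2t^2\det q_2=f_0.$$
So $(C,D)$ is a matrix factorization of $f_0$ over $S_0[[s,t]]$.

\smallskip
\textit{Step 3: the special fibre.}
A bar denotes reduction modulo $(s,t)$. Under the Chevalley isomorphism, $\bar D$ is the sum of a Koszul differential on $x_1,\dots,x_r$ and a homotopy for $f_0$. Thus $X_0=(\bar C,\bar D)$ is, up to shift, the periodic part of the Tate resolution of $k$ over $S_0/(f_0)$. In particular $\sEnd(X_0)$ is a high even $\Ext$ of $k$ with itself. It is killed by $\n$ and has dimension $2^{r-1}$.

Right multiplication by even elements commutes with $\bar D$, and gives an anti-homomorphism
$$(\bar C/\n\bar C)^{\rm even}\to\sEnd(X_0).$$
It is injective, because $\bar D$ and hence every null-homotopic map vanish modulo $\n$. By counting dimensions, it is bijective.

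In $\bar C/\n\bar C$ the $e_i$ anticommute, and $e_1,\dots,e_m$ have square zero. Every even monomial other than $1$ involves one of $e_1,\dots,e_m$, so it kills $e_1\cdots e_r$. Therefore the class $\alpha$ of $e_1\cdots e_r$ is nonzero and satisfies $\sEnd(X_0)\alpha=k\alpha$.

Since $q$ is constant modulo $(s,t)^2$, the derivatives $D_s$ and $D_t$ reduce to $\rho(\bar\omega_1)$ and $\rho(\bar\omega_2)$. Their composite is right multiplication by $\bar\omega_1\bar\omega_2$. As $q$ is diagonal modulo $\n$, the class of this composite is $\alpha$.

\smallskip
\textit{Step 4: the trace.}
Apply $\mathsf K$ repeatedly to $(C,D)$ to get a factorization of $f$ over $S[[s,t]]$. Let $N\in\MCM(R')$ be the associated module, and $X=N/(s,t)N$. The functor $\mathsf K$ is a tensor product with a factorization not involving $s,t$. So it commutes with differentiation in $s,t$ and with reduction modulo $(s,t)$. On the periodic resolution, $\chi$ is the periodicity isomorphism.

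By Step 3 and Theorem \ref{Kno}, the class $\chi^{(d-3)/2}\delta_s\delta_t$ reduces to a nonzero element $\alpha'\in\Ext^{d-1}_R(X,X)$ with $\End_R(X)\alpha'=k\alpha'$. The resolution of $N$ is locally split on $U'$, so the trace commutes with restriction to the closed subscheme $U\subset U'$. Thus $\tau(N)$ restricts to $\tr(\alpha')$, which is nonzero by Lemma \ref{socle}.
\end{proof}

\begin{thm}\label{mainBound}
An isolated hypersurface singularity of odd dimension and corank at least $6$ has no faithful module whose endomorphism ring has finite global dimension.
\end{thm}

\begin{proof}
The dimension is at least $5$, so Propositions \ref{vanish} and \ref{family} both apply.
\end{proof}

\begin{cor}\label{mainGor}
Theorem A holds.
\end{cor}

\begin{proof}
Combine Proposition \ref{reduce} and Theorem \ref{mainBound}.
\end{proof}

\section{Existence of cluster-tilting objects over hypersurfaces of corank five}\label{dim5}

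Fix $\phi_1,\phi_2,\phi_3\in(x,y)k[[x,y]]$, and put
\begin{gather*}
c(x,y,w)=xyw+\prod_{i=1}^3(w+\phi_i^2),\qquad f=z^2+xu^2+yv^2+c,\\
R=k[[x,y,z,u,v,w]]/(f).
\end{gather*}
The quadratic part of $f$ is $z^2$, so $R$ has corank $5$. In this section we prove:

\begin{thm}\label{mainExist}
If $R$ is an isolated singularity, then it has a cluster tilting module.
\end{thm}

The proof passes through the three-dimensional ring
$$B=k[[a,b,w,z]]/(z^2+c(a^2,b^2,w)).$$
The group $G=(\mathbb Z/2)^2$ acts on $B$. Its generator $\sigma_1$ changes the signs of $a$ and $z$, and its generator $\sigma_2$ changes the signs of $b$ and $z$. We shall see that a $G$-stable cluster tilting $B$-module produces a cluster tilting $R$-module, and we shall find such a $B$-module on an equivariant resolution.

\begin{lem}\label{isolated}
\begin{enumerate}
\item Let $\phi_i=\lambda_i(x+y)^m$, where $m\geq1$ and $\lambda_1^2,\lambda_2^2,\lambda_3^2\in k$ are distinct and nonzero. Then $R$ is an isolated singularity, with Tjurina number at least $4m$. In particular these rings fall into infinitely many isomorphism classes.
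\item If $R$ is an isolated singularity, so is $B$.
\end{enumerate}
\end{lem}

\begin{proof}
A hypersurface singularity is isolated if and only if there is no nonconstant formal arc through the origin on which the equation and all its partial derivatives vanish.

(1) Put $\ell=x+y$ and $P=\prod(w+\lambda_i^2\ell^{2m})$. On such an arc,
\begin{gather*}
z=xu=yv=0,\qquad xyw+P=0,\qquad xy+P_w=0,\\
u^2+yw+P_\ell=0,\qquad v^2+xw+P_\ell=0.
\end{gather*}
If $xy=0$, then $P$ has a multiple root, so $\ell=0$ and all coordinates vanish.

Suppose $xy\neq0$. Then $u=v=0$ and $(x-y)w=0$. If $w=0$ we get in turn $P=0$, $\ell=0$, $P_w=0$ and $xy=0$, a contradiction. So $x=y$. The relation $P=wP_w$ forces $\ord w\geq2m\ord x$, since otherwise $-2w^3$ is the only term of lowest order in $P-wP_w$. But then $x^2=-P_w$ has order at least $4m\ord x$, which is absurd.

Finally, $f$ and its partial derivatives lie in the ideal $(x^{4m},y,z,u,v,w)$.

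(2) On a singular arc of $B$ we have $z=c=c_w=ac_x=bc_y=0$. Put $x=a^2$, $y=b^2$, $u=\sqrt{-c_x}$ and $v=\sqrt{-c_y}$, after a ramified change of parameter. This is a singular arc of $R$.
\end{proof}

For the rest of the section we assume that $R$ is an isolated singularity.

\begin{prop}\label{transfer}
Suppose that $B$ has a cluster tilting module $M$ with $\sigma_1^*M\cong\sigma_2^*M\cong M$. Then $R$ has a cluster tilting module.
\end{prop}

\begin{proof}
Put
$$\tilde f=z^2+p^2+q^2+c(a^2,b^2,w),\qquad \tilde R=k[[a,b,w,z,p,q]]/(\tilde f).$$
Let $G$ act on $\tilde R$ through $g_1$, which changes the signs of $a,p$, and $g_2$, which changes the signs of $b,q$. Let $\mathcal C$ be the stable category of $G$-equivariant maximal Cohen-Macaulay $\tilde R$-modules. We show that $\mathcal C$ has a cluster tilting object and that $\mathcal C\simeq\sMCM(R)$.

A module $X\in\MCM(B)$ is free over $k[[a,b,w]]$. If $z$ acts on it by the matrix $\psi$, then $X$ corresponds to the factorization $(z-\psi,z+\psi)$. So changing the sign of $z$ sends $X$ to $X[1]$. Changing the sign of $p$ or of $q$ likewise sends the factorization in Theorem \ref{Kno} to its shift. It follows that
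$$g_j^*\mathsf K(X)\cong\mathsf K(\sigma_j^*X)\qquad(j=1,2).$$
Hence $T=\mathsf K(M)$ is a cluster tilting object of $\sMCM(\tilde R)$, and $g^*T\cong T$ for all $g\in G$.

The functor $\Ind X=\bigoplus_{g\in G}g^*X$ is left and right adjoint to the forgetful functor $\mathcal C\to\sMCM(\tilde R)$. For $X\in\mathcal C$, each of the conditions
$$\Hom_{\mathcal C}(\Ind T,X[1])=0,\qquad \Hom_{\mathcal C}(X,\Ind T[1])=0$$
therefore says that the underlying object of $X$ lies in $\add(T)$. This holds for $X=\Ind T$. Conversely it implies $X\in\add(\Ind T)$, since $|G|$ is invertible in $k$ and so $X$ is a summand of $\Ind X$. Thus $\Ind T$ is cluster tilting in $\mathcal C$.

Let $Z_0$ be the minimal resolution of $\Aff^2/\{\pm1\}$, that is, the total space of $\OO_{\PP^1}(-2)$. It has the tilting bundle $\OO\oplus\OO(1)$, whose endomorphism ring is the skew group ring of $\{\pm1\}$ acting on $\Aff^2$ \cite{KV}. Take one copy of $Z_0$ for $(a,p)$ and one for $(b,q)$, and form the resolution $Z_0\times Z_0\times\Aff^2$ of $\Aff^6/G$. Make the flat base change to the completion of $\Aff^6/G$ at the origin, and let $Z$ be the zero scheme of the invariant function $\tilde f$.

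The function $\tilde f$ is a nonzerodivisor both on the resolution and on the skew group ring. So the product of the two tilting bundles restricts to a tilting bundle on $Z$, with endomorphism ring $\tilde R\rtimes G$. By \ref{tilt} and \cite{Bu},
$$D_{sg}(Z)\simeq D_{sg}(\tilde R\rtimes G)\simeq\mathcal C.$$
This category is idempotent complete, because $\tilde R$ is complete.

The closed points of $Z$ lie on the fibre $\PP^1\times\PP^1$ over the origin. In the chart with coordinates
$$x=a^2,\quad u=p/a,\quad y=b^2,\quad v=q/b,\quad w,\quad z,$$
the function $\tilde f$ equals $f$. On the fibre we have $f_x=u^2$ and $f_y=v^2$, so the only singular closed point in this chart is its origin $o$. Every other chart has $(p^2,a/p)$ or $(q^2,b/q)$ among its coordinates. There the derivative of $\tilde f$ with respect to $p^2$, respectively $q^2$, equals $1$ on the fibre.

Since $\widehat\OO_{Z,o}=R$ is an isolated singularity, $o$ is the only singular point of $Z$. The category $\sMCM(R)$ is idempotent complete, so Theorem \ref{Orlov} gives $\mathcal C\simeq\sMCM(R)$.
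\end{proof}

To resolve $B$ we use a classical simultaneous resolution of type $D_4$ (compare \cite{KM}). We write it out in order to keep track of the symmetries. For $0\leq r\leq3$, let $W_r\subset\Aff^6$ be the hypersurface
$$\zeta^2+\beta^2\eta+P_r=0,\qquad P_r=\prod_{i=1}^r(\eta+t_i^2),$$
with coordinates $\beta,\eta,\zeta$ and $t=(t_1,t_2,t_3)$. Let $G$ act on $W_r$ by changing the signs of two of $\beta$, $\zeta$, $t$. The fibre of $W_3$ over $t=0$ is a $D_4$ surface singularity.

\begin{lem}\label{simult}
There is a $G$-equivariant projective birational morphism $\tilde W\to W_3$ which is an isomorphism over the regular locus of $W_3$, such that $t:\tilde W\to\Aff^3$ is smooth. Over $t=0$ it is the minimal resolution.
\end{lem}

\begin{proof}
For $r\geq1$ the equation of $W_r$ can be written
$$(\zeta-t_r\beta)(\zeta+t_r\beta)+(\eta+t_r^2)(\beta^2+P_{r-1})=0.$$
Blow up the $G$-stable prime divisor $\zeta-t_r\beta=\eta+t_r^2=0$. In the chart $\zeta-t_r\beta=\beta'(\eta+t_r^2)$, put $\zeta'=\beta+t_r\beta'$. The equation becomes
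$$\zeta'^2+\beta'^2\eta+P_{r-1}=0.$$
So this chart is $W_{r-1}$, and $G$ acts on it by the same group of sign changes. In the chart $\eta+t_r^2=\gamma(\zeta-t_r\beta)$, the equation is
$$\zeta+t_r\beta+\gamma(\beta^2+P_{r-1})=0.$$
The points outside the first chart have $\gamma=0$. There the $\zeta$-derivative is $1$, so $t$ is smooth.

Start with $W_3$ and repeat this three times, each time blowing up the closure of the divisor in the first chart. Such a blow-up changes nothing at regular points. Since $W_0$ is smooth over $\Aff^3$, so is the resulting variety $\tilde W$.

Each blow-up has fibres of dimension at most one, and is an isomorphism unless all four factors in the first display vanish. That locus has dimension at most two. Hence $\tilde W\to W_3$ contracts no divisor, and it is crepant. Its fibres are connected because $W_3$ is normal. By adjunction, the fibre over $t=0$ is a crepant resolution of the $D_4$ singularity, so it is the minimal one.
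\end{proof}

Give $a,b,w,z$ the weights $1,1,2,3$. The initial form of the equation of $B$ defines the surface
$$E=\{z^2+a^2b^2w+w^3=0\}\subset\PP(1,1,2,3).$$
It avoids the two singular points of $\PP(1,1,2,3)$. We have $\omega_E=\OO_E(-1)$, of self-intersection $1$. The singular points of $E$ are $o_a=(1:0:0:0)$ and $o_b=(0:1:0:0)$, both of type $D_4$. Let $\Sigma\to E$ be the minimal resolution, and $K$ the canonical class of $\Sigma$.

\begin{prop}\label{resolution}
There is a $G$-equivariant proper birational morphism $Y\to\Spec B$, with $Y$ regular, which is an isomorphism over the punctured spectrum. Its reduced closed fibre is a Cartier divisor isomorphic to $\Sigma$, with normal bundle $\OO_\Sigma(K)$.
\end{prop}

\begin{proof}
Let $J_j\subset B$ be the ideal generated by the monomials of weight at least $j$, and let $Y_1=\Proj\bigoplus_j J_j$ be the weighted blow-up. Its exceptional divisor is $\Proj\bigoplus_jJ_j/J_{j+1}=E$. At every point of $E$, one of $a$, $b$, $z/w$ is a unit of degree one. So $E$ is a Cartier divisor with normal bundle $\OO_E(-1)$. Together with Lemma \ref{isolated}(2), this shows that $Y_1$ is regular outside $o_a$ and $o_b$.

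Consider the chart $Y_1^a$ given by $b=a\beta$, $w=a^2\eta$, $z=a^3\zeta$. It is a hypersurface in a regular scheme, with equation
$$\zeta^2+\beta^2\eta+\prod_{i=1}^3(\eta+t_i^2)=0,\qquad t_i=\phi_i(a^2,b^2)/a=a\psi_i,$$
where the $\psi_i$ are regular functions on the chart. This defines a morphism $Y_1^a\to W_3$. It is equivariant, since $\sigma_1$ changes the signs of $\beta,t$ and $\sigma_2$ changes the signs of $\beta,\zeta$. It maps the divisor $a=0$ isomorphically onto the fibre $t=0$. Put
$$Y^a=Y_1^a\times_{W_3}\tilde W.$$

A point of $Y_1^a$ lying over a singular point of $W_3$ is itself singular, because the equation lies in the square of its maximal ideal. Hence $Y^a\to Y_1^a$ is an isomorphism outside $o_a$. After completing at $o_a$, the scheme $Y^a$ is cut out of $\tilde W\times\Aff^1_a$ by the three equations $t_i=a\psi_i$. Along the fibre over $o_a$, the functions $t_1,t_2,t_3,a$ are part of a regular system of parameters, by Lemma \ref{simult}. So $Y^a$ is regular of dimension three, and $a=0$ is a Cartier divisor on it, equal to the minimal resolution of $E\cap Y_1^a$.

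Do the same at $o_b$, and glue both schemes to $Y_1\setminus\{o_a,o_b\}$. This gives $Y$. The pullback of $E$ is $\Sigma$, and the pullback of $\OO_E(-1)$ is $\OO_\Sigma(K)$.
\end{proof}

The particular form of $c$ was chosen to make the next lemma true.

\begin{lem}\label{plane}
The formula $(X_0:X_1:X_2)=(bw:z:ab^2)$ defines a $G$-equivariant birational morphism $\pi:\Sigma\to\PP^2$.
\end{lem}

\begin{proof}
The group acts on the three coordinates by signs. The anticanonical pencil $(a:b)$ on $\Sigma$ has one simple base point $o$. For $ab\neq0$, the formula maps the corresponding member isomorphically onto the smooth cubic
\begin{equation}\label{pencil}
bX_1^2X_2+aX_0(X_0^2+X_2^2)=0.
\end{equation}
Blow up $\Sigma$ at $o$, and blow up $\PP^2$ at the nine base points of the pencil \eqref{pencil}, including the infinitely near ones. We get two elliptic surfaces over $\PP^1$ whose generic fibres are identified by $\pi$. Both are relatively minimal, since on each a fibre is anticanonical. By uniqueness of the minimal model, $\pi$ extends to an isomorphism between them. Hence $\pi$ is regular on $\Sigma\setminus\{o\}$. It is regular at $o$ as well, because $z\neq0$ there.
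\end{proof}

As $K^2=1$, the map $\pi$ is a composite of eight point blow-ups. Let $e_1,\dots,e_8$ be the total transforms of the exceptional curves, in the order in which they are created, and let $h$ be the pullback of a line. Put
$$(D_0,D_1,\dots,D_{10})=(0,\ e_1,\dots,e_8,\ h,\ 2h).$$
The group $G$ fixes the classes $h$ and $K$. The $e_i$ are the only classes $e$ with $e\cdot h=0$ and $e^2=e\cdot K=-1$. So $G$ permutes the classes $D_j$.

\begin{lem}\label{lines}
Restriction $\Pic Y\to\Pic\Sigma$ is bijective, $Y$ is projective over $B$, and $\omega_Y\cong\OO_Y$. Let $\LL_j$ be the lift of $\OO_\Sigma(D_j)$. Then:
\begin{enumerate}
\item $\Ext^l_Y(\LL_i,\LL_j)=0$ if $l\geq2$, and also if $l=1$ and $i\leq j$.
\item If $N\in D^-(\coh Y)$ and $\RHom_Y(\LL_j,N)=0$ for all $j$, then $N=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D=D_j-D_i$ and $m\geq0$. We claim that
\begin{equation}\label{coh}
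H^2(\Sigma,D-mK)=0,\qquad\text{and}\qquad H^1(\Sigma,D-mK)=0\ \text{ if } i\leq j.
\end{equation}
The first group is dual to $H^0((m+1)K-D)$, and this divisor has negative degree on the nef class $h$.

For the second, start with $m=0$. Pulling back along a blow-up does not change cohomology. Neither does adding the new exceptional curve, since $\OO_{\PP^1}(-1)$ is acyclic. So it suffices to treat $D=lh$ and $D=lh-e_i$ with $l\geq0$. The first case is clear. The second follows from it, because $|lh|$ has no base points on the surface preceding the $i$-th blow-up.

Now let $C\in|-K|$ be a smooth member, of genus one. The degrees $D_j\cdot C$ are $0,1,\dots,1,3,6$. For $i\leq j$ and $m\geq1$, the restriction of $D-mK$ to $C$ therefore has positive degree, and its $H^1$ vanishes. Induction on $m$ proves \eqref{coh}.

The successive quotients of the powers of the ideal sheaf of $\Sigma$ are the sheaves $\OO_\Sigma(-mK)$. By \eqref{coh} with $D=0$, line bundles on $\Sigma$ lift uniquely to all infinitesimal neighbourhoods. By Grothendieck's existence theorem they lift uniquely to $Y$. The lift of an ample bundle is ample. By adjunction $\omega_Y$ is trivial on $\Sigma$, so it is trivial. The theorem on formal functions and \eqref{coh} give (1). They also give $H^1(Y,\LL_j(-\Sigma))=0$, so sections of $\OO_\Sigma(D_j)$ lift to $\LL_j$.

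We prove (2). Lifting the three sections of $\OO_\Sigma(h)$ extends $\pi$ to a proper morphism $\varphi:Y\to\PP^2_B$. Its fibres have dimension at most one, since this holds at closed points. Tensoring a nonzero $N$ with the Koszul complex on generators of the maximal ideal of $B$ keeps it nonzero. So we may assume that the cohomology sheaves of $N$ are supported on $\Sigma$.

The complex $R\varphi_*N$ is right orthogonal to $\OO,\OO(1),\OO(2)$, hence zero. For $1\leq i\leq8$, lift the section defining $e_i$. This gives a map $N\otimes\LL_i^{-1}\to N$ whose cone is supported on $e_i$. So $R\varphi_*(N\otimes\LL_i^{-1})$ is supported at one closed point. It has no hypercohomology, so it too is zero.

Since $R^l\varphi_*=0$ for $l\geq2$, the hypercohomology spectral sequence degenerates. Hence every cohomology sheaf $\mathcal H$ of $N$ satisfies
$$R\varphi_*\mathcal H=R\varphi_*(\mathcal H\otimes\LL_i^{-1})=0\qquad(1\leq i\leq8).$$
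In particular $\mathcal H$ vanishes wherever $\varphi$ is finite, so it is supported on the curves contracted by $\pi$. Let $\Gamma$ be its effective $1$-cycle. Then $\Gamma\cdot h=0$, and
$$\Gamma\cdot e_i=\chi(\mathcal H)-\chi(\mathcal H\otimes\LL_i^{-1})=0.$$
An effective, numerically trivial cycle on $\Sigma$ is zero. So $\mathcal H$ has finite length, and $\chi(\mathcal H)=0$ gives $\mathcal H=0$.
\end{proof}

\begin{prop}\label{stable}
The ring $B$ has a cluster tilting module $M$ with $g^*M\cong M$ for all $g\in G$.
\end{prop}

\begin{proof}
For each $j$ we construct a vector bundle $\mathcal P_j$. Start with $\mathcal P=\LL_j$. For $i=j-1,j-2,\dots,0$ in turn, replace $\mathcal P$ by the middle term of the extension
$$0\to\LL_i^{\oplus r}\to\mathcal P'\to\mathcal P\to0$$
given by a set of $r$ generators of the $B$-module $\Ext^1_Y(\mathcal P,\LL_i)$. By Lemma \ref{lines}(1), after step $i$ we have $\Ext^1_Y(\mathcal P,\LL_l)=0$ for all $l\geq i$. So the final bundle $\mathcal P_j$ satisfies $\Ext^{>0}_Y(\mathcal P_j,\LL_l)=0$ for every $l$. Put
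$$\TT=\bigoplus_{g\in G}\ \bigoplus_{j=0}^{10}g^*\mathcal P_j.$$

The group $G$ permutes the isomorphism classes of the $\LL_l$. Hence $\TT$ is an iterated extension of the $\LL_l$, and $\Ext^{>0}_Y(\TT,\LL_l)=0$ for every $l$. It follows that $\Ext^{>0}_Y(\TT,\TT)=0$. By induction on $j$, each $\LL_j$ lies in the thick subcategory generated by $\TT$. So $\TT$ is a tilting bundle, by Lemma \ref{lines}(2). As $Y$ is regular, $A=\End_Y(\TT)$ has finite global dimension.

Since $\omega_Y\cong\OO_Y$, Grothendieck duality gives
$$\RHom_B(A,B)\cong R\Gamma(Y,\mathcal End\,\TT)=A.$$
Thus $A$ is maximal Cohen-Macaulay. The bundle $\mathcal P_0=\OO_Y$ is a summand of $\TT$. So $M=\Gamma(Y,\TT)$ is a summand of the $B$-module $A$, and has $B$ as a summand. The map $A\to\End_B(M)$ is a map of reflexive modules which is bijective on the punctured spectrum, so it is an isomorphism. By Theorem \ref{Iyama}, $M$ is cluster tilting. It is $G$-stable because $\TT$ is.
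\end{proof}

\begin{proof}[Proof of Theorem \ref{mainExist}]
Combine Propositions \ref{stable} and \ref{transfer}.
\end{proof}

With Theorem \ref{Kno} and Corollary \ref{mainGor}, this determines the largest corank in every dimension above three.

\begin{cor}
Let $d\geq4$. If $d$ is even, no Gorenstein isolated singularity of dimension $d$ has a cluster tilting module. If $d$ is odd, those which have one are hypersurfaces, and the largest corank that occurs among them is exactly $5$.
\end{cor}

\end{document}
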